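\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newcommand{\CC}{\mathbb{C}}\newcommand{\QQ}{\mathbb{Q}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\KK}{\mathbb{K}}\newcommand{\HH}{\mathbb{H}}
\newcommand{\U}{\mathbb{U}}\newcommand{\JJ}{\mathbb{J}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\cZ}{\mathcal{Z}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\fc}{\mathfrak{c}}\newcommand{\fs}{\mathfrak{s}}\newcommand{\fh}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}\newcommand{\hG}{\widehat{\Gamma}}\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}[section]
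\newtheorem{prop}[thm]{Proposition}\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\title[Transversality and Roots of Unity]{Ruan's Conjecture for All Finite Subgroups of $SL_3(\CC)$: Transversality and Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any finite subgroup of $SL_3(\CC)$ and $Y$ any projective crepant resolution of $\CC^3/G$. We prove Ruan's Cohomological Crepant Resolution Conjecture for $[\CC^3/G]$ and $Y$, equivariantly and with the quantum parameters specialized to roots of unity. To do so we prove the Coates--Corti--Iritani--Tseng/Ruan conjecture, including its transversality condition, and show that the symplectic transformation respects the rational structures defined by the Gamma class. In place of toric mirror symmetry we use counts of polynomial curves in $\CC^3/G$.
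\end{abstract}

\maketitle

\section{Introduction}

Let $G\subset SL_3(\CC)$ be a finite group. The variety $X=\CC^3/G$ can be desingularized, without changing its canonical class, either by the orbifold $\cX=[\CC^3/G]$ or by a projective crepant resolution $Y$. The McKay correspondence matches the Betti numbers of $\cX$ and $Y$, but it does not match their cup products. Ruan's Cohomological Crepant Resolution Conjecture \cite{Ru} attributes the difference to rational curves in $Y$. It predicts that the small quantum cohomology of $Y$ becomes the Chen--Ruan cohomology of $\cX$ when the quantum parameters are continued to suitable roots of unity.

A conjecture of Coates--Corti--Iritani--Tseng and Ruan \cite{CIT,CR}, recalled below as Conjecture~\ref{CRC}, asks for a linear symplectic map $\U$ which identifies Givental's cones $\cL_\cX$ and $\cL_Y$ after analytic continuation. Two further facts are needed to pass from an identification of cones to Ruan's prediction. The first is \emph{transversality}, which is condition (c) of that conjecture. It ensures that the quantum product of $Y$ has no pole at the orbifold point. The second is that the quantum parameters take values at that point which are \emph{roots of unity}. Conjecture~\ref{CRC} does not assert this.

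Coates \cite{Co} proved Conjecture~\ref{CRC} in six toric examples, among them $\CC^3/\ZZ_3$ and $\CC^3/\ZZ_4$, and for these two he found the roots of unity by computing $\U$. Coates--Iritani--Jiang \cite{CIJ} constructed $\U$ for every crepant toric wall-crossing and identified it with a Fourier--Mukai transformation. There is now an all-genus theorem for toric Calabi--Yau $3$-orbifolds \cite{TR}. For non-abelian groups there are results of Bryan--Graber \cite{BG}, Bryan--Gholampour \cite{BGh}, Hu \cite{Hu}, Brini--Ma \cite{BM} and Li--Perroni \cite{LP}. These concern orbifolds which satisfy the Hard Lefschetz condition. In dimension three that condition excludes every group whose resolution contains a compact surface, such as Klein's simple group of order $168$. We make no assumption on $G$.

\begin{thm}\label{main}
Let $G\subset SL_3(\CC)$ be finite, let $Y\to\CC^3/G$ be a projective crepant resolution with exceptional divisors $E_1,\dots,E_r$, and let $T=\CC^\times$ act on $\CC^3$ by scalars. The $T$-equivariant quantum connections of $\cX$ and $Y$, with parameters of degree two, converge. They are isomorphic to the restrictions of one algebraic connection, defined on a Zariski-open set $\cM\subset(\CC^\times)^r$, to two open regions. Every path in $\cM$ between these regions determines a transformation $\U$ such that:
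\begin{enumerate}
\item Conjecture~\ref{CRC} holds for $\U$, including transversality, and $\U$ has a non-equivariant limit;
\item $\U(\one)=\one-cz^{-1}+O(z^{-2})$, where $c=\sum c_iE_i$ and each $c_i$ lies in $2\pi\ii\,\QQ$;
\item the non-equivariant limit of $\U$ identifies the $\hG$-rational structures of $\cX$ and $Y$.
\end{enumerate}
\end{thm}

\begin{cor}[The Cohomological Crepant Resolution Conjecture]\label{CCRC}
The $T$-equivariant small quantum product of $Y$ can be analytically continued to a point at which all quantum parameters are roots of unity and at which it is isomorphic, as a graded algebra over $H_T^\bullet(\mathrm{pt})$, to the $T$-equivariant Chen--Ruan cohomology of $[\CC^3/G]$.
\end{cor}

Part (3) is a version with rational coefficients of a proposal of Iritani \cite{Ir1,Ir2}. He observed that it would explain (2). Our argument runs in the other direction.

When $G$ is non-abelian there is no hypergeometric $I$-function to continue. We show instead that, at integer values of the equivariant parameter, one component of the $J$-function counts polynomial curves in the singular variety $X$. This count is the same polynomial for $\cX$ and for $Y$. Shift operators then recover both quantum connections from these polynomials. Next we show that monodromy preserves a lattice coming from the representation ring of $G$. Transversality follows from this and a positivity argument. The roots of unity come from comparing the lattice with the $T$-fixed locus in $Y$.

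Several of the ideas have precedents. Braverman \cite{Br} interpreted $J$-functions as equivariant volumes of spaces of based maps. Our co-ordinates on $\cM$ are analogues of the disc-counting co-ordinates of Chan--Cho--Lau--Tseng \cite{CCLT}. Lemma~\ref{nobubble} adapts the discrepancy argument of de Fernex--Docampo \cite{dFD}. The monoid in Section~\ref{curves} is that of Conway--Parker (see \cite{FV}). Section~\ref{monodromy} uses a periodic form of Dubrovin's mutations of Stokes bases (see \cite{GGI}).

\subsection*{Outline of the Paper}
Section~\ref{statement} states the conjecture and Section~\ref{theory} assembles the general tools. Section~\ref{curves} counts polynomial curves, and Section~\ref{Bmodel} constructs $\cM$ and $\U$. Section~\ref{monodromy} studies monodromy. The proofs are completed in Section~\ref{end}.

\section{Statement of the Conjecture}\label{statement}

\subsection*{General Setup}
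Put $V=\CC^3$, assume that $G\neq1$, and write $\cZ$ for either $\cX$ or $Y$. The action of $T$ lifts to $Y$, and the volume form has weight $3$. If $g\in G$ has eigenvalues $e^{2\pi\ii f_j(g)}$ with $0\le f_j(g)<1$, then its \emph{age} is $\sum_jf_j(g)\in\{0,1,2\}$. Elements of age one are called \emph{junior}. The inverse of an element of age two is junior.

We use the following form of the McKay correspondence \cite{IR,Ba}. The monodromy $g_i$ of the $G$-cover $V\to X$ around $E_i$ is junior, and $E_i\mapsto[g_i]$ is a bijection onto the set of junior conjugacy classes. The $E_i$ form a basis for $H^2(Y;\QQ)$. There is no odd cohomology, and $\dim H^{2p}(Y)$ is the number of conjugacy classes of age $p$. Let $n$ be the total number of classes, and fix an ample class $\omega=\sum\omega_iE_i$ with $\omega_i\in\ZZ$.

Let $H_T(\cZ)$ denote equivariant Chen--Ruan cohomology. It is free of rank $n$ over $H_T^\bullet(\mathrm{pt})=\CC[\lambda]$. We fix a homogeneous basis, and let $\deg$ act as $p$ on basis elements of degree $2p$. For $\cX$ we use the fundamental classes $\one_g$ of the sectors. We write $E_i$ also for the equivariant class of that divisor. The Poincar\'e pairing is defined by localization. Thus $(\one,\one)=1/(|G|\lambda^3)$ on both $\cX$ and $Y$, and $(\one_g,\one_{g^{-1}})=1/(|C(g)|\lambda^{\dim V^g})$, where $C(g)$ is the centralizer.

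\begin{lem}\label{generation}
\textup{(a)} The ring $H^\bullet(Y)$ is generated by the $E_i$, and $H^4(Y)$ is spanned by classes of compact curves.

\textup{(b)} The ring $H_T(\cX)|_{\lambda=1}$, which is the centre of the group algebra $\CC[G]$, is generated by the $\one_{g_i}$.
\end{lem}

\begin{proof}
(a) The compact $E_i$ form a basis for $H_4(Y)$. A non-zero real combination $D$ of them has $\omega\cdot D\cdot D<0$, because it cuts a general hyperplane section in a combination of contracted curves. So the classes $\omega E_i$ with $E_i$ compact form a basis for $H^4(Y)$.

(b) The centre is the algebra of functions on the set of irreducible representations. Every unital subalgebra of it is closed under complex conjugation, and conjugation sends $\one_g$ to $\one_{g^{-1}}$.
\end{proof}

\subsection*{The Quantum Connection}
We take parameters of degree two, namely $\tau=\sum y_i\one_{g_i}$ for $\cX$ and $\tau=\sum(\log y_i)E_i$ for $Y$, and set the Novikov variables to $1$. The quantum connection is $\nabla=d+z^{-1}(d\tau\star_\tau)$. Let $L(\tau,z)=1+O(z^{-1})$ be its standard fundamental solution \cite{Ir1,CIJ}, and put $J=L^{-1}\one=\one+\tau/z+O(z^{-2})$. The operator $L$ is homogeneous of degree zero, its coefficients are polynomial in $\lambda$, and $(L(\tau,-z)\alpha,L(\tau,z)\beta)=(\alpha,\beta)$. For $\cX$ we have $L(0,z)=1$. For $Y$ we have $L=L'e^{-\tau/z}$, where $L'$ is a series in the monomials $y^d=\prod y_i^{E_i\cdot d}$, with $d$ effective, whose constant term is $1$.

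\subsection*{The Crepant Resolution Conjecture}
Givental's space is $\cH_\cZ=H_T(\cZ)\otimes_{\CC[\lambda]}\CC(\lambda)(\!(z^{-1})\!)$, with symplectic form $\operatorname{Res}_{z=0}(f(-z),g(z))\,dz$. Its subspaces $\cH^+_\cZ$ and $\cH_\cZ^-$ involve the non-negative and the negative powers of $z$ respectively. The genus-zero invariants define the germ of a Lagrangian cone $\cL_\cZ$. Its tangent spaces are $\mathsf T_\tau=L(\tau,-z)^{-1}\cH^+_\cZ$, where $\tau$ now has components of every degree, and it is the union of the spaces $z\mathsf T_\tau$ \cite{Gi1}. The cone is continued analytically in the variables of degree two and treated formally in the others.

\begin{conj}[{\cite[Conjecture 2.1]{Co}}]\label{CRC}
After analytic continuation one has $\U(\cL_\cX)=\cL_Y$ for some degree-preserving $\CC(\!(z^{-1})\!)$-linear symplectic isomorphism $\U\colon\cH_\cX\to\cH_Y$ such that:
\begin{itemize}
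\item[(a)] $\U(\one)=\one+O(z^{-1})$;
\item[(b)] $\U$ intertwines multiplication by each untwisted class in $H^2(\cX;\CC)$ with multiplication by its pull-back to $Y$;
\item[(c)] $\U(\cH^+_\cX)\oplus\cH^-_Y=\cH_Y$.
\end{itemize}
\end{conj}

\noindent Condition (b) is vacuous here, since $H^2(\cX;\CC)=0$.

\section{General Theory}\label{theory}

A homogeneous function of $(\lambda,z)$ is determined by its restriction to $(\lambda,z)=(s,1)$, and we use this restriction whenever we write $s$. For a vector $m(s)$ put $\widehat m=s^{\deg}m$. This is the value at $(\lambda,z)=(1,1/s)$ of the extension of $m$ of degree zero, and we pair such vectors at $\lambda=1$. Put $\widehat L=s^{\deg}Ls^{-\deg}$ and $t=e^{2\pi\ii s}$.

\subsection*{Gamma Classes}
Following \cite{Ir1,CIJ}, let $\hG_Y=\prod\Gamma(1+\delta_j)$, where the $\delta_j$ are the equivariant Chern roots of $Y$. Let $\hG_\cX$ multiply $\one_g$ by $\prod_j\Gamma(1-f_j(g)+s)$. Put $K_G=R(G)[t^{\pm1}]$, where $R(G)$ is the representation ring, and define
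\[
\Ch(\rho)=\sum_{[g]}\operatorname{tr}\rho(g^{-1})\one_g,\qquad
\chi(\rho,\rho')=\sum_{m\ge0}\dim\operatorname{Hom}_G(\rho,\rho'\otimes\operatorname{Sym}^mV^*)\,t^{-m}.
\]
Extend $\Ch$ linearly over $\ZZ[t^{\pm1}]$, and extend $\chi$ by $\chi(t^k\xi,t^l\xi')=t^{l-k}\chi(\xi,\xi')$. The \emph{$\hG$-rational structures} are $\hG_\cX\Ch(R(G)\otimes\QQ)$ and $\hG_Y\bigoplus_p(2\pi\ii)^pH^{2p}(Y;\QQ)$, both taken at $s=0$.

For $\xi\in K_G$ and $|\arg s|<\pi$ define the flat section
\[
\fs_\xi(s)=(2\pi s)^{-3/2}(s/e)^{-3s}\,s^{\deg}L\,\hG_\cX\Ch(\xi).
\]
Molien's formula and the identity $\Gamma(x)\Gamma(1-x)=\pi/\sin\pi x$ give
\begin{equation}\label{pairing}
\big(\fs_\xi(-s),\fs_{\xi'}(s)\big)=\chi(\xi,\xi')\qquad\text{for }\operatorname{Im}s<0 .
\end{equation}

Consider at $\tau=0$ the matrix whose columns are the $\fs_\rho$, with $\rho$ irreducible. By Stirling's formula it has an asymptotic expansion $\Delta\in GL_n(\CC[\![s^{-1}]\!])$, whose leading term is the character table. Tseng's quantum Riemann--Roch theorem \cite{Ts} expresses $\cL_\cX$ as the image of the cone of $BG$ under the Stirling expansion of $\hG_\cX$. The cone of $BG$ is a product of $n$ cones of a point \cite{JK}. In terms of tangent spaces these results read as follows.

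\begin{thm}[Tseng, Jarvis--Kimura]\label{Tseng}
For $\cX$ there is a diagonal matrix $v=\operatorname{diag}(v_\rho)$ of power series in $y$, with $v(0)=0$, such that $Q=\widehat L\Delta e^{-sv}$ lies in $GL_n(\CC[\![y,s^{-1}]\!])$.
\end{thm}

The columns of $Q|_{s=\infty}$ are eigenvectors of $d\tau\star_\tau$, with eigenvalues $-dv_\rho$. By Lemma~\ref{generation}(b) the forms $dv_\rho$ are distinct at $y=0$.

\subsection*{Shift Operators}
We do not yet know that anything converges, so we work formally. Give $y_i$ weight $1$ for $\cX$ and weight $\omega_i$ for $Y$. Let $\cR$ be the ring of series $\sum_{m\ge m_0}p_m$ in which $p_m$ is a Laurent polynomial in $y$ of weight $m$ with exponents of size $O(|m|+1)$. Let $\cR_{>0}$ consist of those series with $m_0>0$, and let $\KK_\cZ$ be the fraction field of $\cR$. Put
\[
\cN=H_T(\cZ)\otimes_\CC\KK_\cZ,\qquad M_\cZ=\cN\otimes_{\KK_\cZ[s]}\KK_\cZ(s),\qquad
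\cN^\infty=\{m\in M_\cZ:\widehat m\text{ is regular at }s=\infty\}.
\]
The graded module $H_T(\cZ)[z]\otimes\KK_\cZ$ is the Rees module of the filtration $\cN\cap s^p\cN^\infty$. In particular $\cN\cap\cN^\infty$ is spanned by $\one$. Put $\langle m,m'\rangle=s^{-3}(\widehat m(-s),\widehat m'(s))$, so that $s^3\langle\,,\rangle$ is perfect on $\cN^\infty$.

Let $e^{-\partial_s}$ replace $s$ by $s-1$. For $\cX$ it acts in the basis $\one_g$. For $Y$ it acts on $H^\bullet(Y^T)\otimes\CC(s)$, which is localized equivariant cohomology. The \emph{shift operator} is $S=L\hG e^{-\partial_s}\hG^{-1}L^{-1}$. It commutes with $\nabla$.

\begin{prop}\label{shift}
We have $(Sm)(s+1)=A(s)m(s)$ for a matrix $A$ over $\cR[s]$ whose determinant has degree $3n$ and has all its roots in $[-1,0)$. The operator $s^{-3}S$ maps $\cN^\infty$ bijectively to itself, and
\begin{equation}\label{Spair}
\langle S^{-1}m,Sm'\rangle(s)=-\langle m,m'\rangle(s-1).
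\end{equation}
\end{prop}

\begin{proof}
For $Y$, Iritani \cite[Theorem 3.14 and Remarks 3.10, 3.12]{Ir3} identifies $S$ with an operator which counts sections of a $Y$-bundle over $\PP^1$ and is defined without localization. So $A$ is polynomial. The tangent weights at each fixed point sum to $3$, so $S$ is homogeneous of complex degree $3$, and $s^{-3}S$ preserves $\cN^\infty$.

For $\cX$ the Taylor coefficients of $L^{\pm1}$ are polynomial in $s$, and so is $\hG(s+1)/\hG(s)$. Theorem~\ref{Tseng} shows that $(s+1)^{\deg}As^{-\deg}$ is $s^3Q(s+1)e^vQ(s)^{-1}$ times a scalar of the form $1+O(1/s)$. This bounds the degrees and gives the same conclusions.

By homogeneity $\det L=e^{sa}$, with $a$ independent of $s$. So, up to a factor independent of $s$, we may compute $\det A$ with $L=1$. For $\cX$ we obtain $\prod_{[g],j}(s+1-f_j(g))$. For $Y$, let $F$ range over the fixed components and $w$ over the normal weights of $F$, and put $n_F=\dim H^\bullet(F)$. By the Bia\l ynicki-Birula decomposition, restriction to $Y^T$ has determinant a constant multiple of $\prod_F\prod_{w<0}s^{n_F}$. We therefore obtain
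\[
\prod_F\prod_w\prod_{j=1}^{|w|}(|w|s+j)^{n_F\operatorname{sign}w}.
\]
This gives the roots and the degree, and hence the bijectivity. Equation \eqref{Spair} follows from the reflection formula for $\Gamma$. Indeed, the product of sines which that formula produces changes sign under $s\mapsto s-1$, because the weights sum to $3$.
\end{proof}

\begin{cor}\label{intrinsic}
The lattice $\cN$ is determined by $M_\cZ$ and $S$. Namely, fix any basis for $M_\cZ$. An element $m$ lies in the localization of $\cN$ at a point $a$ of the algebraic closure of $\KK_\cZ$ if and only if $S^jm$ is regular at $a+j$
\begin{itemize}
\item for all $j\ll0$, when $a$ is a negative real number;
\item for all $j\gg0$, otherwise.
\end{itemize}
\end{cor}

\begin{proof}
The matrix $A$ is invertible at $a-1,a-2,\dots$ in the first case and at $a,a+1,\dots$ in the second. Any two bases span the same lattice at all but finitely many points.
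\end{proof}

\subsection*{Periods}
Let $o\in\cZ$ be the limit as $\alpha\to0$ of $\alpha\cdot\mathbf v$, where $\alpha\in T$ and $\mathbf v$ is a general point of $X$. For $\cX$, restriction to $o$ extracts the coefficient of $\one$. For $m\in\cN$ and an integer $k\ge0$ define
\[
\Pi(m)_k=\big(\hG^{-1}L^{-1}m\big)\big|_{o,\;s=k}\in\KK_\cZ .
\]
This makes sense because it equals $\Pi(S^{-k}m)_0$, and $S^{-k}m$ is regular at $s=0$. Identify two sequences if they agree for $k\gg0$, and let $s$ act on sequences as multiplication by $k$. Then $\Pi$ extends to a $\KK_\cZ(s)$-linear map on $M_\cZ$. It turns $S$ into the shift of sequences and $\nabla$ into $d$.

We will repeatedly use the following remark. If sequences with values in a field $\KK$ are linearly dependent over $\KK'(s)$, for an extension $\KK'$ of $\KK$, then they are dependent over $\KK(s)$. To see this, clear denominators and expand in a basis for $\KK'$ over $\KK$.

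\begin{lem}\label{inj}
For $\cX$ the map $\Pi$ is injective. The operator $s^{-3}S$ has distinct eigenvalues on $\cN^\infty/s^{-1}\cN^\infty$, and $\one$ is a cyclic vector for it.
\end{lem}

\begin{proof}
The eigenvalues are the series $e^{v_\rho}$, which are distinct. At $y=0$ the eigenvectors are the central idempotents, and their sum is $\one$. This proves the second assertion.

For the first, the remark lets us assume that $m$ has entries in $\CC[\![y]\!][s]$. If $\Pi(m)=0$ then the coefficient of $\one$ in $L^{-1}m$ vanishes identically, since its Taylor coefficients are polynomials in $s$. By Theorem~\ref{Tseng} this says that
\[
\textstyle\sum_\rho\Delta_{\one,\rho}\,(Q^{-1}\widehat m)_\rho\,e^{-sv_\rho}=0 .
\]
Apply the powers $0,\dots,n-1$ of $s^{-1}\partial$, where $\partial$ is a general constant vector field. To leading order in $s$, the resulting system for the non-zero summands has the Vandermonde matrix of the $-\partial v_\rho$. So every summand vanishes. As $\Delta_{\one,\rho}=\dim\rho+O(1/s)$, we conclude that $m=0$.
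\end{proof}

\section{Polynomial Curves in $\CC^3/G$}\label{curves}

\begin{prop}\label{period}
There are polynomials $P_k\in\QQ[x_1,\dots,x_r]$, and for each of $\cZ=\cX$ and $\cZ=Y$ there are series $x_i^\cZ\in y_i(1+\cR_{>0})$, such that $\Pi(\one)_k=P_k(x^\cZ)$ for all $k\ge1$.
\end{prop}

\noindent The point is that $P_k$ is the same for $\cX$ and $Y$.

\subsection*{Step 1: Spaces of Sections}
The line bundle $\cO(k)$ and the $T$-actions give bundles $X_k$ and $\cZ_k$ over $\PP^1$, with fibres $X$ and $\cZ$. Let $X^\circ$ be a $T$-invariant dense open subset of the smooth locus of $X$. Let $\cA_k$ and $\cB_k$ be the schemes of sections of $X_k$ and $Y_k$ whose value at $\infty$ lies in $X^\circ$. The map $\cB_k\to\cA_k$ is bijective. Since $\cA_k$ has finite type, so does $\cB_k$, by Noetherian induction.

Apply generic smoothness to a stratification of $\cB_k$, and shrink $X^\circ$. Then, for every $f\in\cB_k$, the pull-back by $f$ of the vertical tangent bundle is generated at $\infty$ by global sections. This bundle is therefore globally generated, and it has degree $3k$. So $\cB_k$ is smooth of dimension $3k+3$, and evaluation $\cB_k\times\PP^1\to Y_k$ is smooth.

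It follows that $\cA_k$ has pure dimension $3k+3$. It also follows that the general member of an irreducible component $\fc$ of $\cA_k$ lifts to a section which meets the exceptional locus transversally, at general points of the divisors $E_i$. Let $n_i(\fc)$ be the number of points in which it meets $E_i$.

A \emph{stable section} is a genus-zero stable map to $\cZ_k$, of degree one over $\PP^1$, whose value at $\infty$ lies in $X^\circ$. For $Y$ we take no markings and give a section of class $d$ the weight $y^d$. For $\cX$ we take $m_i$ markings in the sector $[g_i]$ and use the weight $\prod y_i^{m_i}/m_i!$. The virtual dimension is always $3k+3$. As $X_k\to\PP^1$ is affine, each moduli stack of stable sections maps properly to $\cA_k$. The weighted sum of the push-forwards of the virtual classes is thus a cycle
\[
\textstyle\sum_\fc\mu_\cZ(\fc)[\fc],\qquad\mu_\cZ(\fc)\in\cR .
\]

\subsection*{Step 2: Localization}
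Restrict to sections with a fixed general value $\mathbf v$ at $\infty$. Let $\zeta$ be the co-ordinate on $\PP^1$, and let $\alpha\in\CC^\times$ act by $f(\zeta)\mapsto\alpha^kf(\zeta/\alpha)$. The only fixed point in this fibre of $\cA_k$ is $f_0(\zeta)=\zeta^k\mathbf v$. Let $\vol(\fc)\in\QQ$ be the equivariant integral of $1$ over the fibre of $\fc$, with the equivariant parameter $z$ set to $1$.

We compute $\sum\mu_\cZ(\fc)\vol(\fc)$ by virtual localization \cite{GP}. A fixed stable section consists of the lift of $f_0$, possibly with a $T$-fixed stable map to $\cZ$ attached at $\zeta=0$, where the lift passes through $o$. Let $w_j\ge0$ be the tangent weights at $o$. The vertical tangent bundle along the lift is $\bigoplus\cO(kw_j)$. Its sections vanishing at $\infty$ have Euler class $\prod(kw_j)!=\hG|_{o,\,s=k}$. Moving and smoothing the node contribute $1/z(z-\psi)$. So the attached maps, together with the weight of $f_0$, contribute $J|_o$ at $\lambda=kz$. Hence
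\begin{equation}\label{loc}
\textstyle\Pi(\one)_k=\sum_\fc\mu_\cZ(\fc)\vol(\fc).
\end{equation}

\subsection*{Step 3: Gluing}
Let $\mathcal C\to\mathbb A^1$ be the blow-up of $\PP^1\times\mathbb A^1$ at the origin. Its special fibre is $C_1\cup C_2$, where $0\in C_1$ is glued to $\infty\in C_2$. Take a line bundle on $\mathcal C$ of degree $k_j$ on $C_j$, and put $k=k_1+k_2$. Consider sections of the associated bundles over the fibres of $\mathcal C$, with values in $X^\circ$ at $\infty$ and at the node.

Let $\fc_j$ be a component of $\cA_{k_j}$, and let $D$ be a component of $\fc_1\times_{X^\circ}\fc_2$. It has dimension $3k+3$. By global generation, the space of sections of the $Y$-bundle is smooth over $\mathbb A^1$. So $D$ deforms to a unique component $\fc$ of $\cA_k$.

\begin{lem}\label{nobubble}
Let $\overline\cB$ be the closure, among stable sections of the $Y$-bundle, of the locus of genuine sections over the smooth fibres of $\mathcal C$. No point of $\overline\cB$ over a general point of $D$ has a vertical component.
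\end{lem}

\begin{proof}
Suppose not. Then the normalization of $\overline\cB$ contains a divisor which dominates $D$ and whose general point has a tree of vertical components. Near that point choose co-ordinates $(b,\epsilon)$ in which the divisor is $\epsilon=0$. The tree is attached at a point where the section meets some $E=E_i$ transversally, say at $p(b)\in E$. The points $p(b)$ fill an open subset of $E$. Trivialize the line bundle near the attaching point, let $\zeta$ be a fibre co-ordinate there, and let $f$ be the universal map to $Y$.

Let $B_1,\dots,B_l$ be the non-contracted components of the tree which are joined to the section directly or through contracted components only. For general $b$ each node has local equation $xx'=\epsilon^a$ for some $a$. So $B_j$ has a co-ordinate $w$ defined by $\zeta=\zeta_j(b,\epsilon)+\epsilon^{a_j}w$, with $a_j\ge1$. The curve $f(B_j)$ is exceptional and contains $p(b)$. Hence it lies in $E$, and these curves sweep out an open subset of $E$ as $b$ varies. Let $m_j$ be the order of vanishing of $f^*E$ along the family of curves $B_j$.

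We claim that $m_j>a_j$. Let $\varpi$ be the volume form of $Y$. In the co-ordinates $(\zeta,b,\epsilon)$ the map $f$ is defined outside codimension two, so $f^*\varpi$ is holomorphic. Its contraction with $\partial_w=\epsilon^{a_j}\partial_\zeta$ is therefore divisible by $\epsilon^{a_j}$. On the other hand, at a general point of the family of curves $B_j$ there is a vector field $\xi$, tangent to $\epsilon=0$, such that $f_*\partial_w$ and $f_*\xi$ span the tangent plane to $E$. In the co-ordinates $(w,b,\epsilon)$, the function $f^*\varpi(\partial_\epsilon,\partial_w,\xi)$ then vanishes to order exactly $m_j-1$. This proves the claim.

Fix $b$, and let $\eta$ be a local equation for $E$ at $p(b)$. From a small disc in the $\zeta$-plane remove the discs $|\zeta-\zeta_j|<R|\epsilon|^{a_j}$, with $R$ large. For small $\epsilon\ne0$ the remaining region maps close to $p(b)$. So the form $(\eta\circ f)\,d\zeta/(\zeta-\zeta_1)^2$ is holomorphic on it. The integral of this form over the $j$th inner circle is $O(|\epsilon|^{m_j-a_j})$, which tends to zero. By transversality, its integral over the outer circle has a non-zero limit. This contradicts Cauchy's theorem.
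\end{proof}

By the lemma, $D$ occurs with multiplicity one in the specialization of $[\fc]$, and it occurs in the specialization of no other component. Over $X^\circ$ there are no compact curves and no stacky points, so a stable section has no vertical component over the node. By deformation invariance and the splitting axiom, the virtual classes for $k$ therefore specialize to the fibre products of those for $k_1$ and $k_2$. Push forward and compare coefficients of $[D]$. For both choices of $\cZ$ we obtain
\begin{equation}\label{mult}
\mu_\cZ(\fc)=\mu_\cZ(\fc_1)\,\mu_\cZ(\fc_2).
\end{equation}

\subsection*{Step 4: Hurwitz Spaces}
Consider tuples of junior elements modulo the braid moves $(g,g')\mapsto(gg'g^{-1},g)$. They form a monoid under concatenation. The tuples with product $1$ form a central submonoid $\fh$. Its elements index the components of the Hurwitz spaces of $G$-covers of $\PP^1$ which have junior monodromies and a marked unramified point over $\infty$.

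A general member of $\fc$, together with a lift to $V$ of its value at $\infty$, determines such a cover. So $\fc$ has a \emph{type} $h\in\fh$, with $n_i(h)=n_i(\fc)$ entries conjugate to $g_i$.

Conversely, fix $h$ of length $m$ and take $k\gg0$. The equivariant maps from covers of type $h$ to $V$, with poles of order at most $k$ over $\infty$, form a vector bundle of rank $3k+3-m$ over an irreducible Hurwitz space of dimension $m$. So $\cA_k$ has exactly one component $\fc(h,k)$ of type $h$. The stable sections without vertical components over its general point are unobstructed. They contribute $y^{n(h)}$ to $\mu_\cZ$, and all others contribute terms of higher weight.

Components of empty type have $\mu_\cZ=1$. Gluing to these and using \eqref{mult}, we find that $\mu_\cZ(\fc)=\mu_\cZ(\fc(h,k))$ for every $\fc$ of type $h$ and all $k\gg0$. So $\mu_\cZ$ depends only on the type. Gluing along compatible lifts to $V$ concatenates types. Hence $h\mapsto\mu_\cZ(h)y^{-n(h)}$ is a homomorphism $\nu\colon\fh\to1+\cR_{>0}$, and its target is uniquely divisible.

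Inverting $\fh$ in the monoid of all tuples gives a group. In it the group completion of $\fh$ is central, of index $|G|$, because the junior elements generate $G$. The transfer $\gamma\mapsto\gamma^{|G|}$ is a homomorphism, so $\gamma\mapsto\nu(\gamma^{|G|})^{1/|G|}$ extends $\nu$ to the whole group. This extension takes one value $\nu_i$ on all one-term tuples $(g)$ with $g$ conjugate to $g_i$, since these tuples are conjugate in the group. Put $x_i^\cZ=y_i\nu_i$. Then $\mu_\cZ(\fc)=(x^\cZ)^{n(\fc)}$, and \eqref{loc} proves Proposition~\ref{period} with
\[
\textstyle P_k(x)=\sum_\fc\vol(\fc)\,x^{n(\fc)} .
\]

We will need one further property of these series. Let $G'\ne1$ be the stabilizer of a non-zero vector. The crepant resolution $Y'$ of $V/G'$ is the product of a surface with $\CC$. Each of its exceptional divisors $E'_j$ lies over a non-compact divisor $E_{i(j)}$ of $Y$. Every non-compact $E_i$ arises in this way for some $G'$.

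\begin{lem}\label{slice}
We have $x^Y_{i(j)}(y)=x_j^{Y'}(y')$, where $y'_j=y_{i(j)}$.
\end{lem}

\begin{proof}
Let $V^\circ\subset V$ be the set of points whose stabilizer lies in $G'$. Then $V^\circ/G'\to X$ is \'etale, and $Y$ pulls back to an open subset of $Y'$ whose complement has codimension at least two. A general section of $Y'_k$ avoids this complement. Near such a section the stable sections of $Y'_k$, with their obstruction theory, are obtained from those of $Y_k$ by \'etale base change. So the multiplicities $\mu$ agree. Apply this to the type $(g'_j,\dots,g'_j)$ of length $|G'|$ and extract a root.
\end{proof}

\section{The $B$-model Moduli Space and the Symplectic Transformation}\label{Bmodel}

\subsection*{Step 1: An Algebraic Connection}
Embed $\KK=\CC(x_1,\dots,x_r)$ in $\KK_\cZ$ by $x_i\mapsto x_i^\cZ$.

\begin{prop}\label{model}
There is a graded free $\KK[\lambda,z]$-module $\cE$, with a connection, a shift operator, a pairing and a vector $\one$, such that $\cE\otimes\KK_\cZ\cong H_T(\cZ)[z]\otimes\KK_\cZ$ for both $\cZ=\cX$ and $\cZ=Y$, compatibly with all these structures.
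\end{prop}

\begin{proof}
Let $M$ be the $\KK(s)$-span of the shifts of the sequence $(P_k)$. By Lemma~\ref{inj} and Proposition~\ref{period}, $\Pi$ identifies $M_\cX$ with the base change of $M$. So $M$ has dimension $n$ and is closed under differentiation in $x$. The image of $M_Y$ under $\Pi$ contains the base change of $M$. As $M_Y$ also has dimension $n$, the map $\Pi$ identifies the two. By Corollary~\ref{intrinsic}, the two lattices $\cN$ come from one $\KK[s]$-lattice in $M$.

For $\cX$ the lattice $\cN^\infty$ has the basis $(s^{-3}S)^j\one$, $0\le j<n$. We show that the same holds for $Y$. The characteristic polynomial of $s^{-3}S$ on the fibre of an invariant lattice at $s=\infty$ does not depend on the lattice. So for $Y$ too this operator has distinct eigenvalues. On the fibre it commutes with each $E_i\star_\tau$, because $S$ commutes with $\nabla$. By Lemma~\ref{generation}(a) it is therefore quantum multiplication by some class. That class has distinct eigenvalues, so it generates the algebra, and $\one$ is cyclic. Thus both lattices $\cN^\infty$ come from one lattice in $M$. Let $\cE$ be the associated Rees module.

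It remains to compare the pairings. An endomorphism of $M_\cX$ which commutes with $S$ preserves $\cN$, by Corollary~\ref{intrinsic}. If it also preserves $\cN^\infty$, then it preserves the line spanned by $\one$, and so it is a scalar. Hence the sesquilinear forms which satisfy \eqref{Spair}, and which are $O(s^{-3})$ on $\cN^\infty$, form a space of dimension one. These conditions are linear, so the same is true over $\KK$ and over $\KK_Y$. The two pairings have the same non-zero value on $(\one,\one)$. They therefore come from one pairing on $M$.
\end{proof}

Choose a homogeneous basis for $\cE$. Let $\cM\subset(\CC^\times)^r$ be a dense Zariski-open set on which all these structures are regular and the pairing is non-degenerate. Let $B_\cZ$ be the matrix of the isomorphism in Proposition~\ref{model}, and put $\JJ_\cZ=L^{-1}B_\cZ$. Both $\JJ_\cX$ and $\JJ_Y$ satisfy
\begin{equation}\label{PF}
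d\JJ=\JJ\,\Omega,
\end{equation}
where $\Omega$ is the connection matrix of $\cE$. This system plays the role of the Picard--Fuchs equations.

\subsection*{Step 2: Convergence}
Invert the change of variables, so that elements of $\cR$ become series in $x$. Restrict to the curve $x_i=a_iu^{\operatorname{wt}(y_i)}$, with $a\in(\CC^\times)^r$ general. Modulo any power of $\lambda$, and at $z=1$, equation \eqref{PF} is a finite linear system with rational coefficients. It has a fundamental solution over $\CC(\!(u)\!)[\log u]$. Such a system is regular singular, and its formal solutions converge. So each coefficient of $\JJ_\cZ$ converges along the curve.

Now $B_\cZ^{-1}$ is the unique matrix of degree zero, polynomial in $\lambda$ and $z$, such that $\JJ_\cZ B_\cZ^{-1}=1+O(z^{-1})$. This is a finite system of linear equations. So $B_\cZ^{-1}$ converges along the curve, and so does the coefficient of $z^{-1}$ in $L^{-1}$. That coefficient sends $\one$ to $\tau$, and its differential is $d\tau\star_\tau$.

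Suppose that a series $\sum p_m(a)u^m$ from $\cR$ converges for each $a$ in an open set. By Baire's theorem $|p_m|\le C^{m}$ for all $m\geq 1$ on some smaller open set. The exponents of $p_m$ are $O(m)$, so a similar bound holds on every compact subset of $(\CC^\times)^r$.

It follows that the change of variables $x\leftrightarrow y$ and the quantum product converge on the region $\cU_\cZ$ where $a$ is near the compact torus and $u\ne0$ is small. In particular the quantum product of $\cX$ converges near $\tau=0$, and that of $Y$ converges near the large radius limit. By Lemma~\ref{generation} the vector $\one$ generates $M$ under $\nabla$. So $B_\cZ$ is a rational expression in convergent series, and it is meromorphic on $\cU_\cZ$.

\subsection*{Step 3: The Symplectic Transformation}
Choose a path in $\cM$ from $\cU_Y$ to $\cU_\cX$, and continue $\JJ_Y$ along it using \eqref{PF}. Define
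\[
W(\lambda,z)=\JJ_Y\JJ_\cX^{-1},\qquad\U=W(\lambda,-z).
\]
The matrix $W$ is independent of $x$ and preserves degrees. Both $W$ and $W^{-1}$ have entries in $\CC[\lambda](\!(z^{-1})\!)$, so $\U$ has a non-equivariant limit. Both matrices $\JJ_\cZ$ preserve the pairing, so $\U$ is symplectic.

We have $WJ_\cX=J_Y$. The continuation of $J_Y$ keeps the form $\one+z^{-1}\sum(\log y_i)E_i+O(z^{-2})$. Let $u\to0$ in $\cU_\cX$, so that $J_\cX\to\one$. We obtain
\begin{equation}\label{c}
W(\one)=\one+cz^{-1}+O(z^{-2}),\qquad \textstyle c=\sum c_iE_i,
\end{equation}
where $c_i$ is the limit of the continued co-ordinate $\log y_i$ of $Y$. In particular condition (a) holds.

By construction, $\U$ identifies the tangent spaces to $\cL_\cX$ and $\cL_Y$ along the locus of degree two. The Birkhoff factorization of $\JJ_Y$, which recovers $L$ and the flat co-ordinates of $Y$, degenerates only on a proper analytic subset, and the path can be perturbed to avoid it.

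The other directions follow by reconstruction \cite{Gi2}. If $D_1,\dots,D_n$ are polynomials in the operators $z\partial/\partial x_i$, then $\exp(\sum\epsilon_\alpha D_\alpha/z)$ sends a family of points of either cone to a formal family of points of that cone. This operator commutes with $\U$. Apply it to $-zJ(x,-z)$. By Lemma~\ref{generation} we can choose the $D_\alpha$ so that the resulting family meets every nearby ruling $z\mathsf T_\tau$. Hence $\U(\cL_\cX)=\cL_Y$.

\section{Monodromy}\label{monodromy}

We regard the $\fs_\xi$ as flat sections of $\cE$ at $(\lambda,z)=(1,1/s)$ and continue them over the universal cover of $\cM$. For $s\notin(-\infty,0]$ they are holomorphic, and a basis for $K_G$ gives a basis of flat sections. Equation \eqref{pairing} continues to hold.

\begin{prop}\label{lattice}
The monodromy of every loop in $\cM$ preserves the set $\{\fs_\xi:\xi\in K_G\}$.
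\end{prop}

We prove this by characterizing a basis for $K_G$ by its asymptotics as $s\to\infty$.

\subsection*{Distinguished Bases}
We have $\Omega=s\Omega_0+O(1)$, and on $\cU_\cX$ the eigenvalues of $-\Omega_0$ are the forms $dv_\rho$. We may shrink $\cM$ so that the eigenvalues are everywhere distinct. Then the $v_\rho$ continue to functions $u_1,\dots,u_n$ on the universal cover, whose differences are non-constant. Call a point \emph{regular} if the numbers $e^{u_i}$ are distinct there. The regular points form a connected dense open set.

For $a=(i,k)$ with $k\in\ZZ$ put $u_a=u_i+2\pi\ii k$. For $|\theta|<\pi/2$ put
\[
h_\theta(a)=\operatorname{Im}(e^{\ii\theta}u_a),\qquad\HH_\theta=\{s:|\arg s-\theta|\le\pi/2\}.
\]
On the lower and upper boundary rays of $\HH_\theta$, the modulus of $e^{u_as}$ is $e^{h_\theta(a)|s|}$ and $e^{-h_\theta(a)|s|}$ respectively. Call $\theta$ \emph{admissible} at a point if the numbers $h_\theta(a)$ are distinct there. At a regular point, all but countably many $\theta$ are admissible.

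Given a $\ZZ[t^{\pm1}]$-basis $\xi_1,\dots,\xi_n$ for $K_G$, put $\xi_a=t^k\xi_i$. Let $\Phi(s)$ be the matrix with columns $e^{-u_is}\fs_{\xi_i}$. Let $\Phi^\dagger(s)$ be the matrix whose columns are dual, under the pairing, to those of $\Phi(-s)$. Write $\chi_0$ for the coefficient of $t^0$ in $\chi$. Then \eqref{pairing} gives
\begin{equation}\label{gram}
\Phi=\Phi^\dagger\mathsf G,\qquad\mathsf G_{ij}=\sum_{a=(i,k)}\chi_0(\xi_a,\xi_j)\,e^{(u_a-u_j)s}\qquad\text{for }\operatorname{Im}s<0 .
\end{equation}
For $\operatorname{Im}s>0$ the same formula holds with the arguments of $\chi_0$ exchanged. The basis is \emph{$\theta$-distinguished} at a point if:
\begin{itemize}
\item[(D1)] $\chi_0(\xi_a,\xi_b)=\delta_{ab}$ whenever $h_\theta(a)\ge h_\theta(b)$ at that point;
\item[(D2)] $\Phi$ and $\Phi^{-1}$ are bounded as $s\to\infty$ in $\HH_\theta$, uniformly near that point.
\end{itemize}
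Condition (D1) is open. It implies that $\mathsf G-1$ is exponentially small in narrow sectors around the two boundary rays of $\HH_\theta$.

\begin{lem}\label{max}
Suppose that \textup{(D1)} holds on a closed polydisc. Suppose also that each Taylor coefficient of $\Phi^{\pm1}$ at its centre is bounded as $s\to\infty$ in $\HH_\theta$. Then \textup{(D2)} holds in the interior of the polydisc.
\end{lem}

\begin{proof}
Rescale so that the radii are $1$. Let $\|\cdot\|_N$ be the sum of the operator norms of the Taylor coefficients of order less than $N$. This seminorm is submultiplicative. By \eqref{gram}, $\log\|\Phi\|_N-\log\|\Phi^\dagger\|_N$ is exponentially small in the two narrow sectors, uniformly in $N$.

Put $p(s)=\operatorname{Re}(e^{\ii\theta}/s)$. This is harmonic, and it is positive inside $\HH_\theta$. In the two sectors define
\[
\psi_N=\max\big(\log\|\Phi\|_N+p,\ \log\|\Phi^\dagger\|_N-p\big).
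\]
Extend $\psi_N$ by the first entry on the rest of $\HH_\theta$, and by the second on the rest of $-\HH_\theta$. Near the edges of the sectors $|p|$ is comparable to $1/|s|$, so there the maximum equals the entry used for the extension. Hence $\psi_N$ is subharmonic for $|s|\ge R$, where $R$ does not depend on $N$.

By hypothesis $\psi_N$ is bounded above. It is therefore bounded by its maximum on the circle $|s|=R$, and this maximum has a bound independent of $N$. Letting $N\to\infty$ bounds $\Phi$ on $\HH_\theta$ and $\Phi^\dagger$ on $-\HH_\theta$, which is (D2).
\end{proof}

\begin{lem}\label{mutate}
If a $\theta$-distinguished basis exists at a point, and $\theta'$ is admissible there, then a $\theta'$-distinguished basis exists there.
\end{lem}

\begin{proof}
Suppose that $\theta'<\theta$. The other case is the mirror image, using the upper half-plane. For each $b$ consider the finite set
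\[
I_b=\{a:h_\theta(a)<h_\theta(b),\ h_{\theta'}(a)>h_{\theta'}(b)\}.
\]
By (D1) the matrix of $\chi_0$ on $I_b$ is unitriangular. So there are unique integers $m_a$ such that $\xi'_b=\xi_b+\sum_{a\in I_b}m_a\xi_a$ satisfies $\chi_0(\xi_a,\xi'_b)=0$ for all $a\in I_b$.

For $a\in I_b$ the function $e^{(u_a-u_b)s}$ decays on $\HH_\theta\cap\HH_{\theta'}$. In particular $\operatorname{Re}u_a<\operatorname{Re}u_b$, so the $\xi'_i$ form a basis. Its matrix $\Phi'$ satisfies $\Phi'=\Phi(1+o(1))$ on $\HH_\theta\cap\HH_{\theta'}$.

By (D1) we have $\chi_0(\xi_b,\xi'_b)=1$. If $\chi_0(\xi_a,\xi_b')\neq0$ with $a\ne b$, then $h_\theta(a)<h_\theta(b)$ and $a\notin I_b$, so $h_{\theta'}(a)<h_{\theta'}(b)$. The calculation which gave \eqref{gram} now gives $\Phi'=\Phi^\dagger(1+o(1))$ on the remaining part of $\HH_{\theta'}$. This part lies in $-\HH_\theta$, so (D2) holds. Together the two estimates show that $\mathsf G'\to1$ along the lower boundary ray of $\HH_{\theta'}$. By admissibility this is (D1).
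\end{proof}

\subsection*{Proof of Proposition~\ref{lattice}}
At the point $\tau=0$ for $\cX$, the irreducible representations satisfy (D1) with $\theta=0$, by the definition of $\chi$. They satisfy the other hypothesis of Lemma~\ref{max} by Theorem~\ref{Tseng}. Applying that lemma to the quantum connection of $\cX$, we find that they are distinguished near $\tau=0$. So the set of regular points which have a distinguished basis is non-empty. It is clearly open.

This set is also closed among the regular points. Let $x_1$ be a regular point in its closure, and choose $\theta$ admissible at $x_1$. The order of the numbers $h_\theta(a)$ is constant near $x_1$. By Lemma~\ref{mutate} there is a $\theta$-distinguished basis at points arbitrarily close to $x_1$, and Lemma~\ref{max} extends it to $x_1$. So every regular point has a $\theta$-distinguished basis for every admissible $\theta$.

Take two regular points over the same point of $\cM$. Choose distinguished bases $\xi_i$ and $\xi_i'$ at them, with the same $\theta$. Number the exponents so that $u_i'-u_i$ is constant. The two bases of flat sections satisfy the same difference equation in $s$, because $S$ is defined on $\cE$. So they are related by a matrix $b(t)$ which is holomorphic on $\CC^\times$.

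By (D2) the function $e^{(u_i-u'_j)s}b_{ij}(t)$ is bounded as $s\to\infty$ in $\HH_\theta$. Apply Cauchy's estimate as $t\to0$ and as $t\to\infty$. We find that $t^k$ can occur in $b_{ij}$ only if $e^{\ii\theta}(u_i-u'_j+2\pi\ii k)$ is real on an open set. This forces $i=j$ and determines $k$. So $b$ is diagonal, with entries $\beta_it^{k_i}$. Finally \eqref{pairing} and (D1) give $\beta_i^2=1$. The two bases therefore span the same $\ZZ[t^{\pm1}]$-module of flat sections.\qed

\section{Transversality and Roots of Unity}\label{end}

\subsection*{Step 1: A Lattice in the Cohomology of $Y$}
We first control $W$ as a function of $s$. Along a ray $\tau=\tau_0+\omega\log u$, write $\omega\star_\tau=\omega+\sum_{e>0}C_eu^e$ and $L'=\sum L_du^d$. Then
\[
\textstyle(d+\operatorname{ad}\omega)L_d=-\sum_{e>0}C_eL_{d-e}.
\]
On $H^\bullet(Y^T)$, the operator $\omega$ is $s$ times a real diagonal matrix, plus a constant nilpotent matrix which commutes with it. So $L'$ is meromorphic in $s$, with real poles.

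When $|\operatorname{Im}s|\ge\max(1,|\operatorname{Re}s|)$ we have $\|(d+\operatorname{ad}\omega)^{-1}\|\le C/d$. The method of majorants then gives
\[
\textstyle\|L'\|\le\exp\big(C\sum\|C_e\||u|^e/e\big)\le\exp(C'|s|^N)
\]
for some $N$. The inverse of $L'$ obeys a similar bound, by compatibility with the pairing. So do the other factors of $W$, which are polynomial in $s$ or solve differential equations whose coefficients are polynomial in $s$. Thus $W$ is meromorphic on $\CC$ and satisfies such a bound in this region. Define
\[
\Lambda=\hG_Y^{-1}W\hG_\cX\Ch(K_G\otimes\QQ),\qquad\gamma=\hG_Y^{-1}W\hG_\cX\one .
\]
The class $\gamma$ lies in $\Lambda$, because $\Ch$ of the regular representation is $|G|\one$. By \eqref{c}, and because $c_1^T(Y)=3\lambda$, we have $\gamma=1+c+{}$terms of higher degree.

The elements of $\Lambda$ restrict to periodic functions of $s$ on $Y^T$, since the shift operators of $\cX$ and $Y$ agree on $\cE$. Rotating $x_i$ once in $\cU_Y$ multiplies $L$ on the right by $e^{-2\pi\ii E_i}$. So Proposition~\ref{lattice} shows that
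\begin{equation}\label{Pic}
e^{2\pi\ii E_i}\Lambda=\Lambda\qquad\text{for all }i.
\end{equation}

\subsection*{Step 2: Transversality}
Let $W_0\colon H^\bullet_{\rm CR}(\cX)\to H^\bullet(Y)$ be the value of $W$ at $(\lambda,z)=(0,1)$. Condition (c) says that $\U$, followed by projection, maps $\cH^+_\cX$ bijectively to $\cH_Y^+$. By the graded Nakayama lemma it suffices to check this at $\lambda=0$. There it says that $W_0(H^{\le2k}_{\rm CR}(\cX))$ is complementary to $H^{>2k}(Y)$ for each $k$. This is clear unless $k=1$. The dimensions match, so we must show that $N_0=W_0^{-1}H^4(Y)$ meets $H^{\le2}_{\rm CR}(\cX)$ trivially.

By Lemma~\ref{generation}(a), $H^4(Y)$ is the sum of the images of the operators $(e^{2\pi\ii E_i}-1)(e^{2\pi\ii E_j}-1)$. By \eqref{Pic}, the subspace $N_0$ is therefore defined over $\QQ$ for the $\hG$-rational structure of $\cX$. The corresponding complex conjugation sends $\one_g$ to a \emph{positive} multiple of $\one_{g^{-1}}$.

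Consider the classes in $H_T(\cZ)$ whose pairing with every class in $H_T(\cZ)$ is polynomial in $\lambda$, and let $I_\cZ$ be their image at $\lambda=0$. This space carries the form $[\alpha,\beta]=((-1)^{\deg}\alpha,\beta)|_{\lambda=0}$. Since $\U$ is symplectic and $\U^{\pm1}$ have non-equivariant limits, $W_0$ restricts to an isometry $I_\cX\to I_Y$. The space $I_\cX$ is spanned by the $\one_g$ with $V^g=0$. The space $H^4(Y)$ lies in $I_Y$ by Lemma~\ref{generation}(a), and it is isotropic for degree reasons. So $N_0$ is an isotropic subspace of $I_\cX$ which is closed under conjugation.

An element of $N_0\cap H_{\rm CR}^{\le2}(\cX)$ thus has the form $\alpha=\sum a_g\one_g$, summed over junior classes with $V^g=0$, and it satisfies $[\bar\alpha,\alpha]=0$. But $[\bar\alpha,\alpha]$ is a combination of the $|a_g|^2$ with positive coefficients. Hence $\alpha=0$. This proves Theorem~\ref{main}(1).

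\subsection*{Step 3: The Weights of $c$}
For a fixed component $F\subset Y^T$ and a class $\alpha\in H^2_T(Y)$, write $\alpha_F\lambda$ for the restriction of $\alpha$ to a point of $F$.

\begin{lem}\label{weights}
We have $c_F\in2\pi\ii\,\QQ$ for every $F$.
\end{lem}

\begin{proof}
Let $\gamma_F(t)$ be the restriction of $\gamma$ to a point of $F$, so that $\gamma_F=1+c_Fs+O(s^2)$. It suffices to show that $\gamma_F^{n_F}\in\CC^\times\cdot\QQ(t)$, since we can then take the logarithmic derivative at $t=1$.

By Lemma~\ref{generation}(a), the classes $e^{2\pi\ii E_i}$ generate over $\QQ(t)$ the algebra
\[
\textstyle\mathsf R=\prod_F\bigoplus_p(2\pi\ii)^pH^{2p}(F;\QQ)\otimes\QQ(t).
\]
In particular we may assume that the weights $\omega_F$ are distinct. Order the fixed components by decreasing $\omega_F$. The class $\gamma$ is invertible, so \eqref{Pic} and a dimension count give $\Lambda\otimes\QQ(t)=\mathsf R\gamma$.

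As $\QQ[t^{\pm1}]$ is a principal ideal domain, $\Lambda$ has a basis which contains, for each $F$, a block of $n_F$ elements vanishing on all components before $F$. The matrix of restrictions of this basis to $Y^T$ is block triangular. The diagonal block for $F$ has determinant
\[
d_F(t)\in\CC^\times\cdot\gamma_F^{n_F}\,\QQ(t).
\]

Let $\beta$ be a basis element in the block for $F$. The flat section $f=L\hG_Y\beta$ is holomorphic for $\operatorname{Re}s>0$, because it is the continuation of a section $L\hG_\cX\Ch(\xi)$. Let $u\to0$ along the ray of Step 1. Away from a discrete set of values of $s$, the restriction $(e^{\tau}f)|_F$ converges locally uniformly to $(\hG_Y\beta)|_F$. Indeed $L'=1+O(u)$, and the components after $F$ contribute positive powers of $|u|$. By the maximum principle $(\hG_Y\beta)|_F$ is holomorphic for $\operatorname{Re}s>0$. Hence so is
\[
\textstyle D_F=d_F\prod_w\Gamma(1+ws)^{n_F}.
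\]

Our flat sections form a basis at every $s$ with $\operatorname{Re}s>0$, and $\det L$ is an exponential. So $\prod_FD_F$ has no zeros in this half-plane, and neither does any factor $D_F$. Therefore $d_F\prod_{w<0}(1-t^w)^{-n_F}$ is holomorphic and nowhere zero on $\CC^\times$. By Step 1, the logarithm of its modulus is bounded above by a power of $|\log|t||$ as $t\to0$ and as $t\to\infty$. It is therefore a constant times a power of $t$. Thus $d_F\in\CC^\times\cdot\QQ(t)$, as required.
\end{proof}

\subsection*{Step 4: The Coefficients of $c$}
Let $E_i$ be compact. As $\alpha\to\infty$ in $T$, a general point of $E_i$ flows to some fixed component $F(i)$. The set of all points which flow to $F(i)$ is smooth and irreducible, and it lies over the origin of $X$. So its closure is $E_i$. In particular the $F(i)$ are distinct, and $E_i$ has positive weight at $F(i)$. If another compact divisor $E_j$ meets $F(i)$, then $F(i)$ comes before $F(j)$. So the weights $(E_j)_{F(i)}$, indexed by the compact divisors, form an invertible triangular integer matrix.

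Suppose first that $V^G\ne0$. Then $Y$ is the product of a surface with $\CC$. The same argument applies to the exceptional curves of the surface, all of which are compact. Lemma~\ref{weights} then gives $c_i\in2\pi\ii\,\QQ$ for all $i$.

In general let $E_i$ be non-compact, and choose $G'$ and $j$ with $i=i(j)$. By Lemma~\ref{slice}, the function $\log y_i(x)$ is the pull-back of the function $\log y'_j(x')$ for $Y'$ along the map $x'_j=x_{i(j)}$.

Since $H^4(Y')=0$, the vector $\one$ and its first derivatives form a basis for the connection of $G'$ at $\lambda=0$. In this basis the connection matrix is rational, and it is regular on both regions $\cU$ for $G'$. So its polar locus does not contain the image of $\cM$, and we can perturb our path so that its image avoids this locus. By \eqref{c}, $c_i$ then equals the coefficient $c'_j$ for some path for $G'$. This lies in $2\pi\ii\,\QQ$, by the previous paragraph.

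Subtract the non-compact terms from $c$, and apply Lemma~\ref{weights} and the triangular matrix to what remains. This proves Theorem~\ref{main}(2).

\subsection*{Step 5: Rational Structures}
Call a class \emph{rational} if it lies in $\prod_p(2\pi\ii)^pH_T^{2p}(Y;\QQ)$. Let ${}^\vee$ act by $(-1)^p$ on $H_T^{2p}$. Let $\ell$ be an integer combination of the $E_i$. By \eqref{pairing} and \eqref{Pic}, and because $\U$ is symplectic,
\[
(2\pi\ii)^{-3}\,t^{3/2}\int_Y\gamma^\vee\gamma\,e^{2\pi\ii\ell}\,\hG_Y^\vee\hG_Y\in\QQ(t).
\]
The class $\hG_Y^\vee\hG_Y=\prod\pi\delta_j/\sin\pi\delta_j$ is rational, and the classes $e^{2\pi\ii\ell}$ span localized cohomology. By duality $\gamma^\vee\gamma$ is rational. Its component of degree four is $2\gamma_4-c^2$, where $\gamma_4$ is that of $\gamma$. So $\gamma_4$ is rational, and hence so is the non-equivariant limit of $\gamma$. By \eqref{Pic}, Lemma~\ref{generation}(a) and a dimension count, the non-equivariant limit of $\Lambda$ is $\bigoplus_p(2\pi\ii)^pH^{2p}(Y;\QQ)$. This completes the proof of Theorem~\ref{main}.\qed

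\subsection*{Conclusions}
We can now deduce Ruan's conjecture, following \cite{CR} and \cite[Corollary 3.1]{Co}.

\begin{proof}[Proof of Corollary~\ref{CCRC}]
By transversality there is a Birkhoff factorization $WL_\cX^{-1}=L_Y^{-1}\Theta$ which is holomorphic near the point $\tau=0$ for $\cX$. Here $L_Y$ is the continued fundamental solution of $Y$. The matrix $\Theta$ has degree zero, is invertible over $\CC[\lambda,z]$, fixes $\one$ and intertwines the quantum connections. So $\Theta|_{z=0}$ intertwines quantum multiplication by classes of degree two, and on those classes it is the differential of the change of flat co-ordinates. By Lemma~\ref{generation} it is an algebra isomorphism. By \eqref{c}, the point $\tau=0$ corresponds to the point $\tau=c$ for $Y$. There the quantum parameter of a curve class $d$ is $e^{c\cdot d}$, and this is a root of unity by Theorem~\ref{main}(2).
\end{proof}

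Step 2 also shows that, if $G$ has an element of age two, then $\U$ contains a positive power of $z$ for every path in $\cM$. Otherwise $N_0$ would equal $H^4_{\rm CR}(\cX)$, which is not closed under conjugation. So for such groups no path in $\cM$ yields a transformation of the simpler Bryan--Graber form.

One would like Theorem~\ref{main} for subgroups of $SL_N(\CC)$ for every $N$, and with integer coefficients in part (3). We have proved neither. Dimension three was used essentially in Lemma~\ref{generation} and in the positivity argument of Step 2.

\end{document}
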